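\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
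\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\eps}{\varepsilon}

\title{Two-torsion in class groups of monogenic extensions of even degree: arbitrary heights and base fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Siad bounded the average size of the $2$-torsion in the class groups of monogenised number fields of even degree, using a height for which all roots of a typical defining polynomial have the same size. We compute these averages exactly over every base number field, and prove that they are the same for a wide class of heights. This class contains the maximum of the coefficients and the Weil height of the generator. No tail estimate is assumed, the conditions at $2$ are arbitrary, and the polynomials need not define maximal orders.

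The results follow from one formula for the average size of a Selmer group in $K^\times/K^{\times2}$. We prove it by cutting off the cusp uniformly in the sizes of the individual roots.
\end{abstract}

\tableofcontents

\section{Introduction}

Gauss's genus theory determines the $2$-torsion in the narrow class group of every quadratic field. In higher even degree, the first results on its average size were obtained by Siad \cite{Si2}, for fields with ring of integers $\Z[x]/(f)$. There the base field is $\Q$, and $f=x^n+a_1x^{n-1}+\dots+a_n$ is ordered by $\max|a_i|^{1/i}$. We remove both restrictions. The simplest case of our main theorem is the following.

\begin{thm}\label{sample}
Let $F$ be a number field and let $n\ge4$ be even. Consider the monic $f\in\OO_F[x]$ of degree $n$ with squarefree discriminant, Galois group $S_n$, and a prescribed positive number of real roots at each real place of $F$. Order them either by the largest absolute value of a conjugate of a coefficient, or by the Weil height of a root. Then, for $K=F[x]/(f)$,
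\[
\Avg|\Cl(K)[2]|=|\Cl(F)[2]|\,(1+2^{1-u}),\qquad u=\operatorname{rank}\OO_K^\times/\OO_F^\times .
\]
\end{thm}

\begin{cor}\label{odd}
At least half of these polynomials define a field whose class group has the same $2$-rank as that of $F$. In particular, a number field with odd class number has infinitely many monogenic $S_n$-extensions of degree $n$ with odd class number.
\end{cor}

\subsection{Class group heuristics}

The heuristics of Cohen--Lenstra--Martinet--Malle predict the average $1+2^{1-r_1-r_2}$ for $|\Cl(K)[2]|$ over $S_n$-fields of odd degree and signature $(r_1,r_2)$. Bhargava \cite{Bh} proved this for cubic fields, and Ho--Shankar--Varma \cite{HSV} obtained the matching upper bound for fields defined by binary forms. Breen \cite{Br} predicts the same value in even degree when genus theory is absent.

Bhargava--Hanke--Shankar \cite{BHS} discovered that the average is larger for monogenised cubic fields. Siad treated all odd degrees in \cite{Si1} and all even degrees in \cite{Si2}. Swaminathan \cite{Sw} extended these results to binary forms with any fixed leading coefficient. The theorems of \cite{Si2,Sw} are upper bounds, sharp under a conjectural tail estimate, for families unramified at $2$. Bhargava--Shankar--Wang \cite{BSW2} have since developed orbit counting over global fields, and they remark that it should carry these bounds to other base fields.

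The heuristics are not supposed to depend on the choice among reasonable orderings, but the proofs above do. The height $\max|a_i|^{1/i}$ is homogeneous, so the orbits being counted fill the dilates of a fixed region. If we order by $\max|a_i|$ instead, a typical $f$ has one large root and $n-1$ bounded ones. These polynomials have density zero for the first height, and the corresponding symmetric matrices stay close to the cone of matrices of rank one. The nearest precedent we know for such a count is the work of Shankar--Siad--Swaminathan \cite{SSS} on unit-monogenised cubic fields.

\subsection{Preliminary definitions}

Fix an even $n\ge4$ and a number field $F$ of degree $d$, with ring of integers $\OO$. At an infinite place $v$, put $d_v=[F_v:\R]$ and let $|\cdot|_v$ be the usual absolute value. At a finite place, let $q_v$ be the size of the residue field. We abbreviate $k^\times/k^{\times2}$ to $k^\times/2$.

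Let $U$ be the affine space of monic polynomials of degree $n$, and $\Delta$ the discriminant. For separable $f\in U(\OO)$, put $K=K_f=F[x]/(f)=F[\theta]$ and $R=\OO[\theta]$. The conductor of $R$ is $\ff=f'(\theta)\mathfrak D_{K/F}^{-1}$. For $f\in U(\OO_v)$ we define $K_v$, $R_v$, $\ff_v$ in the same way. At every place, $\nu_v$ is the number of fields in the product $K_v$. The roots of $f\in U(F_\infty)$ at $v$ are labelled so that $|\theta_{v,1}|\ge\dots\ge|\theta_{v,n}|$.

\begin{defn}\label{height}
A \emph{height} is a semialgebraic function $H\colon U(F_\infty)\to\R$ with bounded sublevel sets, for which there is $c>0$ such that $H(\tilde f)\le\max(H(f),1/c)$ whenever
\[
|\theta_{v,i}(\tilde f)|\le c\max(1,|\theta_{v,i}(f)|)\quad\text{for all }v,i.
\]
\end{defn}

The Mahler measure $\prod_{v,i}\max(1,|\theta_{v,i}|)^{d_v}$, which is a power of the Weil height of $\theta$, is a height. So is $H_w(f)=\max_{v,i}|a_i|_v^{1/w_i}$ for any positive rational weights with
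\[
w_1\ge w_2-w_1\ge\dots\ge w_n-w_{n-1}\ge0 .
\]
This includes $w=(1,\dots,1)$ and $w=(1,2,\dots,n)$. We verify this in Section \ref{shapes}, where we also recover the ordering of \cite{Si2}.

\begin{defn}
An \emph{acceptable family} is given by sets $\Sigma_v$ of separable polynomials, as follows. For finite $v$, the set $\Sigma_v\subset U(\OO_v)$ is non-empty and open with boundary of measure zero. For almost all $v$ it contains every $f$ with $v(\Delta)\le1$. For infinite $v$, it consists of all separable $f\in U(F_v)$, with a prescribed number of real roots if $v$ is real. The family $\fR$ is the set of $f\in U(\OO)$ that have Galois group $S_n$ and lie in every $\Sigma_v$.
\end{defn}

The fields $K_f$ with $f\in\fR$ share a signature $(r_1,r_2)$, with $r_1+2r_2=nd$. We write $\Avg$ for the limit as $X\to\infty$ of the average over $\{f\in\fR:H(f)<X\}$. We write $\PP_v$ and $\EE_v$ for probability and expectation on $\Sigma_v$. At infinite places these are applied only to constant quantities. For a property that is tested place by place, $\PP$ denotes the product of the local probabilities.

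When $F=\Q$, the \emph{oriented class group} $\Cl^*(K)$ is the group of pairs $(I,\pm1)$, with $I$ a fractional ideal, modulo the pairs $((\alpha),\operatorname{sgn}N\alpha)$.

\subsection{Outline of the results}

Genus theory enters through five sums over $a\in F^\times/2$:
\begin{align*}
\cG&=\textstyle\sum_a\PP\big(K(\sqrt a)/K\text{ is unramified at all places}\big),\\
\cG^+&=\textstyle\sum_a\PP\big(K(\sqrt a)/K\text{ is unramified at all finite places}\big),\\
\cS&=\textstyle\sum_a\PP\big(a\OO_K\text{ is the square of an ideal}\big),\\
\cS^+&=\textstyle\sum_a\PP\big(a\OO_K\text{ is the square of an ideal and $a$ is totally positive in }K\big),\\
\cS^\ff&=\textstyle\sum_a\PP\big(a\ff\text{ is the square of an ideal}\big).
\end{align*}

\begin{thm}[Main theorem]\label{main}
For every number field $F$, even $n\ge4$, acceptable family and height,
\[
\Avg|\Cl(K)[2]|=\cG+\frac{\cS+\cS^\ff}{2^{r_1+r_2}},\qquad
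\Avg|\Cl^+(K)[2]|=\cG^++\frac{\cS^+}{2^{r_2}}+\frac{\cS^\ff}{2^{nd/2}}.
\]
If $F=\Q$ and $r_1>0$, then also
\[
\Avg|\Cl^*(K)[2]|=\cG^++\frac{\cS+\cS^\ff}{2^{r_1+r_2-1}}.
\]
\end{thm}

When $r_1=0$ we simply have $\Cl^*=\Cl\times\Z/2\Z$.

The constants are easy to make explicit over $\Q$. Let $e_p$ be the probability that $f$ is a square modulo $p$. For $D\in\{-4,8,-8\}$, let $t_D$ be the probability that $K_2(\sqrt D)/K_2$ is unramified. Put
\[
\Pi=\prod_{p\ne2}(1+e_p),\qquad \Pi'=\prod_{p\ne2}\big(1+(-1)^{\frac{p-1}2}e_p\big).
\]

\begin{cor}\label{overQ}
Let $F=\Q$ and suppose that every $\Sigma_p$ consists of polynomials defining maximal orders. Then
\[
\cS=\cS^\ff=2(1+e_2)\Pi,\qquad \cG^+=(1+t_{-4}+t_8+t_{-8})\Pi .
\]
If $r_1=0$, then $\cS^+=\cS$ and $\cG=\cG^+$. If $r_1>0$, then $\cS^+=\cS/2$ and
\[
\cG=\tfrac12\cG^++\tfrac12(1-t_{-4}+t_8-t_{-8})\Pi'.
\]
For the family of all monogenised fields of a given signature,
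\[
e_p=\frac{p^{1-n/2}}{p+1},\qquad t_{-4}=2^{-n/2}e_2,\qquad t_{8}=t_{-8}=2^{-n}e_2 .
\]
\end{cor}

\begin{rem}
When $2$ is unramified, our values for $\Cl$ and $\Cl^+$ equal the upper bounds of \cite{Sw}. They are larger than the constants in the arXiv version of \cite{Si2}, whose count of the cusp omits the non-trivial square classes coming from $\Q^\times$, such as $-1$. For instance, if all $e_p$ vanish, the average is $1+4/2^{r_1+r_2}$ rather than $1+3/2^{r_1+r_2}$.
\end{rem}

Theorem \ref{main} is a special case of a formula for arbitrary local conditions on square classes. Call a class in $K_v^\times/2$ \emph{even} if its valuation is even at each place above $v$. A \emph{Selmer structure} assigns a subgroup $\cL_v(f)\subset K_v^\times/2$ to each $f\in\Sigma_v$. We require it to be locally constant in $f$, the square classes of nearby polynomials being identified by continuity of the roots. For almost all $v$, we require $\cL_v(f)$ to be the group of even classes whenever $v(\Delta)\le1$. Let $\Sel(f)$ be the group of $\delta\in K^\times/2$ lying in every $\cL_v(f)$.

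Put $A_\delta(\alpha,\beta)=\Tr(\delta\alpha\beta/f'(\theta))$. Fix a non-trivial character $\psi$ of $\Ad_F/F$, and let $\gamma_v(A)$ be the Weil index \cite{We} of $x\mapsto\psi_v(A(x,x))$. Let $(\ ,\ )_v$ be the Hilbert symbol of $F_v$. Haar measures are normalised so that $\OO_v$ and $F_\infty/\OO$ have volume $1$.

\begin{thm}\label{selmer}
For every acceptable family, height and Selmer structure,
\begin{equation}\label{master}
\Avg|\Sel(f)|=\sum_{a\in F^\times/2}\Bigg[\prod_v\PP_v(a\in\cL_v)+\sum_{j=0}^1\prod_v\EE_v\Big(2^{-\nu_v}\sum_{\delta\in\cL_v}(a,N\delta)_v\,\gamma_v(A_\delta)^j\Big)\Bigg],
\end{equation}
and the series converges absolutely. The number of $f\in\fR$ with $H(f)<X$ is asymptotic to $\Vol(\Omega_X)\prod_{v\nmid\infty}\Vol(\Sigma_v)$, where $\Omega_X=\{f\in\prod_{v\mid\infty}\Sigma_v:H(f)<X\}$.
\end{thm}

By class field theory, this covers ray class groups and class groups of orders as well. The case of orders was raised in \cite{Si2}, and we record one explicit answer.

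\begin{cor}\label{orders}
Let $F=\Q$ and suppose that $R_2$ is maximal throughout $\Sigma_2$. Let $i_p$ be the expected number of invertible fractional $R_p$-ideals whose square is $R_p$ or $pR_p$. Then, for every height,
\[
\Avg|\Pic(R)[2]|=\cG_0+2^{1-r_1-r_2}\Big(\prod_p i_p+\prod_p(1+e_p)\Big),
\]
where $\cG_0$ is the expression given for $\cG$ in Corollary \ref{overQ}.
\end{cor}

We do not obtain a rate of convergence, higher moments, or the ordering by discriminant.

\subsection{Strategy}

As in \cite{BHS,Si2}, square classes become orbits of orthogonal groups on self-adjoint operators. We count these with Bhargava's averaging method \cite{Bh}, in adelic form (compare \cite{Po,BSW2}). We first fix the size of every root up to a factor of $2$, and adapt both the averaging set and the metric to these sizes. The cusp is then described by successive minima in this metric. A lemma on degrees of polynomials bounds the minima from below. A Gaussian integral bounds the probability that they are small. In the worst case these two bounds cancel exactly, and the large sieve disposes of that case.

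For the tail estimate, we follow the principle of \cite{Bh2,BSW1} that a condition modulo $p^2$ should be lifted to a condition of codimension two modulo $p$. Our lift uses Hecke's theorem that the class of the different is a square. Square roots of the different were related to symmetric matrices in \cite{Sw}. Here we apply Hecke's theorem to $\OO_K$ when $R$ is \emph{not} maximal, and obtain operators that are irregular modulo the primes dividing the index.

Finally, Weil indices replace the calculation of $2$-adic masses genus by genus. Selmer structures were used for class groups of cubic fields in \cite{BSS}. That paper also describes heuristics of Siad--Venkatesh, which attribute the effect of monogenicity to a spin structure. The quadratic function $\gamma_v(A_\delta)$ plays a similar role in \eqref{master}.

\subsection{Organisation of the paper}

Section \ref{param} contains the algebra. Sections \ref{reduction} and \ref{cusp} contain the geometry of numbers, and Section \ref{sieve} proves the tail estimate. Theorem \ref{selmer} is proved in Section \ref{mass}. The remaining statements are deduced in Section \ref{consequences}.

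\section{The parametrisations}\label{param}

From now on $S$ denotes a finite set of places containing the infinite and dyadic ones. We write $\Sel_S(K)$ for the group of classes in $K^\times/2$ that are even outside $S$.

\subsection{Orbits of self-adjoint operators}

We recall the correspondence of \cite{Wo,BG,SW}. Let $k$ be a field of characteristic $0$, let $f\in U(k)$ be separable, and let $K=k[\theta]$. By Euler's formula, $\Tr(P(\theta)/f'(\theta))$ is the coefficient of $x^{n-1}$ in $P$ when $\deg P<n$. Hence $A_1$ is hyperbolic, $\det A_\delta=(-1)^{n/2}N\delta$, and $R$ is self-dual for $A_1$ when $f$ is integral.

Let $(W,A)$ be a non-degenerate quadratic space of dimension $n$, and put $G=\SO(A)$. Let $V$ be the space of self-adjoint operators and $\pi\colon V\to U$ the characteristic polynomial. An operator $T\in\pi^{-1}(f)$ makes $W$ a free $K$-module of rank one, and a generator identifies $A$ with some $A_\delta$. So the $\mathrm O(A)(k)$-orbits on $\pi^{-1}(f)$ correspond to the $\delta\in K^\times/2$ with $A_\delta\cong A$, and the stabiliser is $K^\times[2]$. Summing over the $G(k)$-orbits that belong to a given $(f,\delta)$, we get
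\begin{equation}\label{groupoid}
\sum_T\frac1{|G_T(k)|}=\frac2{|K^\times[2]|}.
\end{equation}

For $\alpha,\beta\in W$, let $P_{\alpha\beta}$ be the polynomial of degree less than $n$ with $P_{\alpha\beta}(\theta)=\delta\alpha\beta$. Lagrange interpolation gives
\begin{equation}\label{lagrange}
P_{\alpha\beta}(x)=f(x)A\big((x-T)^{-1}\alpha,\beta\big)=f(x)\sum_{r\ge0}A(T^r\alpha,\beta)x^{-r-1}.
\end{equation}

Over $F$, call $T$, or the pair $(f,\delta)$, \emph{generic} if $f$ is irreducible and $\delta\notin F^\times K^{\times2}$.

\begin{lem}[Degree bound]\label{degree}
Let $T$ be generic and let $Y\subset W$ have dimension $i$, with $0<i<n/2$. Then $\deg P_{\alpha\beta}\ge2i-1$ for some $\alpha,\beta\in Y$.
\end{lem}

\begin{proof}
Suppose not, and put $s=n-2i$. By \eqref{lagrange}, $Y$ is orthogonal to $Y_s=Y+TY+\dots+T^sY$, so $\dim Y_s\le i+s$. As $T$ has no proper non-zero invariant subspace, each inclusion in $Y_0\subset\dots\subset Y_s$ is strict. Therefore $\dim Y_1=i+1$, and $Y\cap T^{-1}Y$ is a hyperplane in $Y$. Imposing $i-1$ linear conditions in turn, we find $\alpha\ne0$ with $\alpha,\dots,T^{i-1}\alpha\in Y$. Then $A(T^r\alpha,\alpha)=0$ for $r\le s+2i-2=n-2$. By \eqref{lagrange}, $\delta\alpha^2\in F$, a contradiction.
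\end{proof}

\subsection{Orbits over local rings}

An operator is \emph{regular} if its minimal polynomial has degree $n$. Let $v\nmid2$ be finite and let $f\in U(\OO_v)$ be separable. By Nakayama's lemma, the $\theta$-stable lattices in $K_v$ on which $\theta$ is regular modulo $v$ are the lattices $\alpha R_v$. The number of them that are self-dual for $A_\delta$ is
\[
w_v^0(f,\delta)=\#\{\alpha\in K_v^\times/R_v^\times:\delta\alpha^2\in R_v^\times\}.
\]
This is at most $|(\OO_{K_v}^\times/R_v^\times)[2]|\le2^n$. It vanishes unless $\delta$ is even, and it equals $1$ on even classes if $R_v$ is maximal.

At any finite place with $v(\Delta)\le1$, the order $R_v$ is maximal and $f$ has a simple irreducible factor modulo $v$. So $K_v$ has an unramified factor, and $a\in F_v^\times$ is even in $K_v$ only if $v(a)$ is even. If moreover $v\nmid2$, the norm maps the $2^{\nu_v}$ even classes onto $\OO_v^\times/2$. Thus
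\begin{equation}\label{good}
2^{1-\nu_v}\sum_{N\delta=b}w_v^0(f,\delta)=\mathbf 1[v(b)\text{ is even}]\qquad(b\in F_v^\times/2,\ v\nmid2,\ v(\Delta)\le1).
\end{equation}

By Hasse--Minkowski, only finitely many quadratic spaces of dimension $n$ over $F$ contain a lattice that is self-dual outside $S$. Let $\mathcal A_S$ be this finite set. We fix such a lattice in each space and use it to define $G(\OO_v)$ and $V(\OO_v)$ for $v\notin S$. At these places $G(F_v)$ is transitive on self-dual lattices.

\begin{lem}[Lifting by Hecke's theorem]\label{hecke}
For each $A\in\mathcal A_S$ there is a compact open set $\mathcal C_A=\mathcal C_{A,S}\times\prod_{v\notin S}V(\OO_v)$ in $V(\Ad_\fin)$ with the following property. For each irreducible $f\in U(\OO)$ there is a coset of $\Sel_S(K)$ such that, for $\delta$ in this coset, $A_\delta$ is isomorphic to some $A\in\mathcal A_S$. Moreover, each corresponding $T$ is $G(\Ad_\fin)$-conjugate to an element of $\mathcal C_A$ that is irregular modulo every $v\notin S$ at which $R$ is not maximal.
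\end{lem}

\begin{proof}
The class of the absolute different of a number field is a square \cite[Theorem 176]{He}. Applying this to $K$ and $F$, we can write $\ff=\delta_0I_0^2$. We take the coset of $\delta_0$.

The $A_\delta$-dual of a fractional $\OO_K$-ideal $I$ is $\delta^{-1}\ff I^{-1}$. So for $v\notin S$ some $\OO_{K_v}$-ideal is self-dual. If $R_v$ is not maximal, this lattice is not of the form $\alpha R_v$, and $\theta$ is irregular on its reduction.

Now let $v\in S$ be finite, with uniformiser $\varpi$. For any $\delta$ there is an $\OO_{K_v}$-ideal $I$ with $I\subset I^\vee\subset\varpi^{-1}I$. Enlarge $I$ to a lattice $M$ that is maximal subject to $A_\delta(x,x)\in\OO_v$. Then $M\subset(2\varpi)^{-1}I$, so $2\varpi T$ preserves $M$. All such maximal lattices are isometric \cite[91:2]{OM}, so they form at most two $G(F_v)$-orbits. Hence $T$ is conjugate into a fixed compact set.
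\end{proof}

\subsection{Change of measure formula}

Choose an invariant volume form on $G$. Where $\Delta\ne0$, the exact sequence $0\to\operatorname{Lie}G\to V\to T_fU\to0$ compares $dT$ with $dg\,df$, and their ratio is a $G$-invariant function. Over $\overline F$, take $A$ to be the identity and $T$ diagonal. The determinant of $Y\mapsto[T,Y]$ and the Jacobian of $\pi$ on diagonal matrices are then both $\pm\prod_{i<j}(\theta_i-\theta_j)$. So the ratio is a constant in $F^\times$, and we scale the form on $G$ to make it $1$.

Put $I_v(\phi,T)=\int_{G(F_v)}\phi(g^{-1}Tg)\,dg$. At every place we obtain
\begin{equation}\label{measure}
\int_{V(F_v)}\phi=\int_{U(F_v)}\ \sum_{T\in G(F_v)\backslash\pi^{-1}(f)}\frac{I_v(\phi,T)}{|G_T(F_v)|}\,df .
\end{equation}
The product of the measures $dg$ is the Tamagawa measure, so $G(F)\backslash G(\Ad)$ has volume $2$ \cite{We2}. The volumes $c_v=\Vol(G(\OO_v))$ are $1+O(q_v^{-2})$.

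For $v\notin S$, the indicator function of the $T\in V(\OO_v)$ with regular reduction has orbital integral $c_vw_v^0$. By \eqref{groupoid}, \eqref{good} and \eqref{measure}, over the set $v(\Delta)\le1$ the map $\pi$ carries Haar measure on $V(\OO_v)$ to $c_v$ times Haar measure.

\section{Reduction theory}\label{reduction}

\subsection{Heights and shapes}\label{shapes}

A \emph{shape} $\rho$ consists of real numbers $\rho_{v,1}\ge\dots\ge\rho_{v,n}\ge1$ for each infinite $v$. Put
\[
Q_i=\prod_{v\mid\infty}\rho_{v,i}^{d_v},\qquad Q=Q_1,\qquad|\rho|=\prod_{i=1}^nQ_i^{n+1-i},\qquad
\cB(\rho)=\{f:|\theta_{v,i}|\le\rho_{v,i}\text{ for all }v,i\}.
\]
The set $\cB(\rho)$ lies in a box $|a_i|_v\ll\rho_{v,1}\cdots\rho_{v,i}$ of volume $\asymp|\rho|$. \emph{All estimates below are uniform in $\rho$, and $o(\cdot)$ refers to $Q\to\infty$.} Semialgebraic sets may vary with $\rho$, but they always have bounded complexity. By Tarski--Seidenberg, our constructions preserve this property.

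For a shape consisting of powers of $2$, let $\Omega_{X,\rho}$ be the set of $f\in\Omega_X$ with $\rho_{v,i}/2<\max(1,|\theta_{v,i}|)\le\rho_{v,i}$ for all $v,i$. These sets partition $\Omega_X$.

\begin{lem}\label{dyadic}
For large $X$, the sum of $|\rho|$ over the shapes with $\Omega_{X,\rho}\ne\emptyset$ is $O(\Vol(\Omega_X))$.
\end{lem}

\begin{proof}
Let $f\in\Omega_{X,\rho}$. By Definition \ref{height}, $\Omega_X$ contains all polynomials with the signature of $f$ whose roots satisfy $c\rho_{v,i}/4<|\theta_{v,i}|\le c\rho_{v,i}/2$. These sets are disjoint for distinct $\rho$. To bound their volume, use the same pattern of conjugate pairs as $f$. Let the roots range over intervals or discs of radius $\asymp\rho_{v,i}$, with the $i$th and $j$th at distance $\gg\rho_{v,i}$ for $i<j$. The Vandermonde Jacobian shows that the volume is $\gg|\rho|$.
\end{proof}

Let us check that $H_w$ is a height. Put $Y=\max(1,H_w(f))$, $w_0=0$, $a_0=1$ and $r=Y^{w_i-w_{i-1}}\ge1$. Jensen's formula and the concavity of $w$ give
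\[
r^{n-i}\prod_{j\le i}\max(1,|\theta_{v,j}|)\le\prod_{j=1}^n\max(r,|\theta_{v,j}|)\le\sum_{j=0}^n|a_j|_vr^{n-j}\le(n+1)Y^{w_i}r^{n-i}.
\]
So $|a_i(\tilde f)|_v\le Y^{w_i}$ in Definition \ref{height} once $c$ is small.

In \cite{Si2}, $F=\Q$ and polynomials are counted up to translation. Let $f^\flat$ be the real translate of $f$ with trace zero, and let $w=(1,\dots,n)$. The function $H_0=\max(|a_1|,H_w(f^\flat))$ is comparable to the size of the largest root, so it is a height. A translation class with $H_w(f^\flat)<X$ has $2X/n+O(1)$ members with $H_0<X$. Its height in \cite{Si2} is $H_w(f^\flat)+O(1)$. For $H_0$, both counts in Theorem \ref{selmer} are asymptotic to a constant times a power of $X$. Thus our averages also hold in the ordering of \cite{Si2}.

\subsection{An averaging set adapted to the shape}

Fix $A\in\mathcal A_S$. Let $\cT\subset V(F_\infty)$ be a $G(F_\infty)$-invariant semialgebraic set with $\pi(\cT)\subset\cB(\rho)\setminus\{\Delta=0\}$. Its mass is
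\[
m(\cT)=\int\sum_{T\in G(F_\infty)\backslash(\cT\cap\pi^{-1}(f))}\frac{df}{|G_T(F_\infty)|}.
\]

Every $T\in\cT$ is conjugate at $v$ to a block diagonal matrix in one of finitely many fixed bases in which $A=\sum\pm x_i^2$. The eigenvalues appear in order of decreasing size. The blocks have size one, except that a conjugate pair $a\pm bi$ at a real place gives $\left(\begin{smallmatrix}a&-b\\b&a\end{smallmatrix}\right)$. After cutting $\cT$ into boundedly many invariant pieces, we may assume that the bases and the number $s=|G_T(F_\infty)|$ are fixed. Choose a semialgebraic set $\mathcal R$ of these block matrices meeting each orbit once. We write $|x|$ for the Euclidean norm in the fixed basis.

Let $D_v=\operatorname{diag}(\rho_{v,i}^{1/2})$, and define
\[
G_\rho=\{h\in G(F_\infty):\|D_vh_vD_v^{-1}\|\le2\text{ for all }v\},\qquad\cV=(Q_1\cdots Q_n)^{(n+1)/2}.
\]
The compact set $G_\rho$ contains $\exp Y$ whenever $|Y_{ij}|_v$ is at most a small constant times $(\rho_{v,j}/\rho_{v,i})^{1/2}$ for all $i<j$. Hence
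\begin{equation}\label{volG}
\Vol(G_\rho)\gg\prod_{i<j}(Q_j/Q_i)^{1/2}=\cV/|\rho|.
\end{equation}
Let $\phi_\infty(T)$ be the number of $(h,r)\in G_\rho\times\mathcal R$ with $T=h^{-1}rh$. This is a semialgebraic function bounded by $s$. Using \eqref{measure} for the second identity, we have
\begin{equation}\label{phiinf}
\int_{G(F_\infty)}\phi_\infty(g^{-1}Tg)\,dg=s\Vol(G_\rho)\mathbf 1_\cT(T),\qquad\int\phi_\infty=s\Vol(G_\rho)\,m(\cT).
\end{equation}

\section{Averaging and cutting off the cusp}\label{cusp}

\subsection{The averaging identity}

Let $\phi_0=\phi_S\otimes\bigotimes_{v\notin S}\mathbf 1_{V(\OO_v)}$ be a non-negative, locally constant, compactly supported function on $V(\Ad_\fin)$. We assume that $\pi$ is integral on its support. It is invariant under a compact open subgroup $\cK=\cK_S\times\prod_{v\notin S}G(\OO_v)$. For $\cK$-invariant $\phi$ with $0\le\phi\le\phi_0$, put $I(\phi,T)=\int_{G(\Ad_\fin)}\phi(g^{-1}Tg)\,dg$.

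Let $\sum'$ denote a sum over the $G(F)$-orbits of generic $T\in V(F)\cap\cT$, each weighted by $1/|G_T(F)|$. By \eqref{groupoid}, a pair $(f,\delta)$ has total weight $1$. Unfolding and \eqref{phiinf} give
\begin{equation}\label{average}
s\Vol(G_\rho)\sum\nolimits'I(\phi,T)=\int_{G(F)\backslash G(\Ad)}\ \sum_{T\text{ generic}}\phi(g_\fin^{-1}Tg_\fin)\,\phi_\infty(g_\infty^{-1}Tg_\infty)\,dg.
\end{equation}
We may insert any non-negative function of $(f,\delta)$ on both sides.

The space $G(F)\backslash G(\Ad)/\cK$ is a finite union of quotients $\Gamma\backslash G(F_\infty)$, each with a fixed $g_\fin$. We work on one of them and write $g$ for $g_\infty$. Say that $T\in V(F)$ \emph{occurs at $g$} if $\phi_0(g_\fin^{-1}Tg_\fin)\phi_\infty(g^{-1}Tg)\ne0$. Since $\phi_0$ has compact support, there is a fixed $\Gamma$-stable $\OO$-lattice $L\subset W$ such that $A(T^rL,L)\subset\OO$ for $0\le r<n$ and all such $T$. By \eqref{lagrange}, $P_{\alpha\beta}\in\OO[x]$ for $\alpha,\beta\in L$. Put $\Lambda=\{T\in V(F):A(TL,L)\subset\OO\}$.

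Define $\|\alpha\|_g=c_0\max_v|D_vg_v^{-1}\alpha|$. If the constant $c_0$ is large enough, every $T$ occurring at $g$ satisfies
\begin{gather}
|A(\alpha,\beta)|_v,\ |A(T\alpha,\beta)|_v\le\|\alpha\|_g\|\beta\|_g,\label{small}\\
\big|\text{coefficient of $x^j$ in }P_{\alpha\beta}\big|_v\le\|\alpha\|_g\|\beta\|_g\,\rho_{v,1}\cdots\rho_{v,n-1-j}.\label{coeff}
\end{gather}
Indeed, the definition of $G_\rho$ reduces both to the case $g=1$ and $T\in\mathcal R$. There \eqref{small} is clear. For \eqref{coeff}, write $f(x)(x-T)^{-1}$ as the sum of the polynomials $f(x)/(x-\theta_{v,i})$ times the spectral projections, which have norm $1$.

Choose successively shortest $F$-independent vectors $\alpha_1,\dots,\alpha_n\in L$, and put $\mu_i=\|\alpha_i\|_g$. Up to constants, the minima of $L$ as a $\Z$-lattice are the $\mu_i$, each repeated $d$ times. By Minkowski's second theorem, $\prod\mu_i^d\asymp(Q_1\cdots Q_n)^{1/2}$, and $\sum\OO\alpha_i$ has bounded index in $L$. So the coordinates $A(T\alpha_i,\alpha_j)$, for $i\le j$, identify $\Lambda$ with a sublattice of bounded index in $\OO^{n(n+1)/2}$. The support of $\phi_\infty(g^{-1}\cdot g)$ lies in the box
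\[
\mathcal P_g=\{T:|A(T\alpha_i,\alpha_j)|_v\le\mu_i\mu_j\},\qquad\Vol(\mathcal P_g)\asymp\cV .
\]
Therefore
\begin{equation}\label{points}
\#\{T\text{ occurring at }g\}\ll\cV\prod_{i\le j}\max\big(1,(\mu_i\mu_j)^{-d}\big).
\end{equation}

Fix $\eta>0$, small in terms of $n$ and $d$. The \emph{main body} consists of the points of $\Gamma\backslash G(F_\infty)$ that satisfy $\mu_1\ge Q^\eta$ and have a representative with $\|g\|\le Q^\eta$. Its complement is the \emph{cusp}.

\begin{lem}\label{shallow}
The cusp has measure $O(Q^{-c})$ for some $c>0$.
\end{lem}

\begin{proof}
By the description of $\Gamma\backslash G(F_\infty)$ through Siegel sets \cite{Bo}, the points with no representative of norm at most $Q^\eta$ have measure $O(Q^{-c})$. Let $\|g\|\le Q^\eta$, and let $h$ range over a fixed compact connected neighbourhood of $1$. By invariance of the measure, it suffices to show that the $h$ with $\mu_1(gh)<Q^\eta$ have measure $O(Q^{-c})$.

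A non-zero $\alpha\in L$ with $\|\alpha\|_{gh}<Q^\eta$ has size $Q^{O(\eta)}$ at every place, so there are $Q^{O(\eta)}$ candidates. By the product formula, each has $|g_v^{-1}\alpha|\ge Q^{-O(\eta)}$ for every $v$. Choose $v$ with $\rho_{v,1}\ge Q^{1/d}$. The first coordinate of $h_v^{-1}g_v^{-1}\alpha$ must be $O(Q^{\eta-1/(2d)})$.

For unit vectors $x$, the functions $h\mapsto(h^{-1}x)_1$ form a compact family of non-zero rational functions of bounded degree in Cayley coordinates. So the set where one of them has absolute value at most $t$ has measure $O(t^{c'})$, with $c'>0$ depending only on $n$. The total is $O(Q^{O(\eta)-c'/(2d)})$, as required.
\end{proof}

\subsection{Isotropic frames}

\begin{lem}\label{frames}
Let $1\le k<n/2$ and $Q^{-O(1)}\le m_1\le\dots\le m_k\le1$. Consider the $g\in\Gamma\backslash G(F_\infty)$ for which $m_i/2\le\mu_i\le m_i$ for $i\le k$, and $\alpha_1,\dots,\alpha_k$ span an isotropic subspace. They form a set of measure
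\[
\ll_\eps Q^\eps\prod_{i=1}^km_i^{d(n-2i)}(Q_1\cdots Q_{n-2i})^{-1/2}.
\]
\end{lem}

\begin{proof}
A \emph{frame} is a $k$-tuple of independent vectors spanning an isotropic subspace. By Witt's theorem, $G(F_\infty)$ is transitive on frames in $W\otimes F_\infty$. It preserves the Leray measure $\lambda$ attached to the Gram map $z\mapsto(A(z_i,z_j))_{i\le j}$.

\emph{Step 1: unfolding.} For $g$ as in the statement, add to each $\alpha_j$ suitable $\OO$-multiples of the earlier $\alpha_i$. This gives $\gg\prod_{i<j}(m_j/m_i)^d$ frames $z$ in $L$ with $\|z_j\|_g\ll m_j$. Each generates a submodule of bounded index in $L\cap Y$, where $Y$ is its span. Such frames lie in finitely many $\Gamma$-orbits. Indeed, there are finitely many orbits of isotropic subspaces $Y$ \cite{Bo}, and the stabiliser of $Y$ induces an arithmetic subgroup of $\mathrm{GL}(Y)$.

We integrate the number of these frames over the set $\mu_1\ge m_1/2$, and unfold each orbit. The stabiliser $J$ of a rational frame is an extension of $\SO(Y^\perp/Y)$ by a unipotent group. The inner integral is over $(\Gamma\cap J)\backslash J(F_\infty)$. By Borel--Harish-Chandra, this space has finite volume unless $Y^\perp/Y$ is a hyperbolic plane over $F$.

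In that case $Y$ lies in two rational isotropic subspaces $Y^\pm$ of dimension $k+1$. An element of $J(F_\infty)$ multiplies the covolumes of $L\cap Y^\pm$ by $t^{\pm1}$, and $\log t$ fibres the quotient over $\R$ with compact fibres. The unweighted norm $|g^{-1}\cdot|$ induces a majorant of $A$ on $Y^\perp/Y$. So in this norm the product of the two covolumes is $\asymp\operatorname{covol}(L\cap Y)^2\ll1$. Each covolume is at least $Q^{-O(1)}$ when $\mu_1\ge m_1/2$. Hence $\log t$ lies in an interval of length $O(\log Q)$.

Scaling $z_i$ by $m_i$ multiplies $\lambda$ by $m_i^{d(n-k-1)}$, and $(n-k-1)+(k-i)-(i-1)=n-2i$. In all cases, the measure to be estimated is therefore
\[
\ll\log Q\cdot\prod_{i=1}^km_i^{d(n-2i)}\cdot\prod_{v\mid\infty}\int\exp\Big(-\sum_i|D_vz_i|^2\Big)\,d\lambda_v(z).
\]

\emph{Step 2: the Gaussian integral.} Push the Gaussian forward under the Gram map. The resulting density is bounded by a constant times the $L^1$-norm of its Fourier transform. By Fatou's lemma, so is the integral against $\lambda_v$.

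Evaluate the Fourier transform at a symmetric $k\times k$ matrix with singular values $y_1\le\dots\le y_k$. Diagonalising it by an orthogonal or unitary congruence shows that the absolute value of the transform is a constant times
\[
\prod_{i=1}^k\prod_{j=1}^n(\rho_{v,j}^2+y_i^2)^{-d_v/4}.
\]
The Jacobian of this diagonalisation is the Vandermonde of the eigenvalues over $\R$, and $\prod y_i\prod_{i<j}|y_i^2-y_j^2|$ over $\mathbb C$. In both cases it is $O(\prod y_i^{d_vi-1})$. So the $L^1$-norm is
\[
\ll\prod_{i=1}^k\int_0^\infty y^{d_vi}\prod_{j=1}^n\max(\rho_{v,j},y)^{-d_v/2}\,\frac{dy}y
\ll(\log Q)^k\prod_{i=1}^k(\rho_{v,1}\cdots\rho_{v,n-2i})^{-d_v/2}.
\]
For $1\le y\le\rho_{v,1}$ we bounded the maximum below by $\rho_{v,j}$ when $j\le n-2i$, and by $y$ for the other $2i$ values of $j$. The two remaining ranges converge and satisfy the same bound without the logarithm.
\end{proof}

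\subsection{Special classes}

Define $m_*$ by $m_*^{2d}Q_1\cdots Q_{n-2}=Q^\eta$. Consider generic pairs $(f,\delta)$ with $f\in U(\OO)\cap\cB(\rho)$ and $A_\delta\cong A$. Call such a pair \emph{special} if $\delta$ is the class of $P(\theta)$ for some $P\in\OO[x]$ of degree less than $n$ whose $x^j$-coefficient is at most $m_*^2\rho_{v,1}\cdots\rho_{v,n-1-j}$ in absolute value, for all $j$ and $v$.

\begin{lem}\label{special}
There are $O(|\rho|Q^{-1/3})$ special pairs.
\end{lem}

\begin{proof}
Multiplication by a unit makes any box in $F_\infty$ comparable to a ball of the same volume. So the number of possible $P$ is
\[
\ll\prod_{j=0}^{n-1}\max(1,m_*^{2d}Q_1\cdots Q_{n-1-j})\ll Q^{n\eta}Q_{n-1}.
\]

Fix $P$. By genericity it is not a constant times a square, so it has a root of odd multiplicity. The resultant $\operatorname{Res}(f,P)=N(P(\theta))$ lies in a square class determined by $A$. Fix $a_1,\dots,a_{n-2}$. For all but $O(1)$ values of $a_{n-1}$, the polynomial $f-a_n$ takes distinct values at the distinct roots of $P$. For such $a_{n-1}$, the resultant, viewed as a polynomial in $a_n$, has a root of odd multiplicity. This persists modulo all primes not dividing a certain non-zero integer of size $Q^{O(1)}$.

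By Weil's bound for character sums, $a_n$ therefore avoids at least a third of the residue classes modulo all but $O(\log Q)$ primes. It lies in a box of volume $\asymp B=Q_1\cdots Q_n$. The large sieve \cite[\S12.1]{Se} bounds the number of such $a_n$ by $O(B)$ divided by the number of these primes of norm at most $B^{1/2}$. This gives $O(B^{1/2}\log Q)$. The total is
\[
\ll|\rho|\,Q^{n\eta}Q_{n-1}\big((Q_1\cdots Q_{n-1})^{-1}+B^{-1/2}\log Q\big)\ll|\rho|\,Q^{n\eta-1/2}\log Q,
\]
since $n\ge4$ implies $Q_{n-1}^2\le Q_2Q_3$.
\end{proof}

\begin{prop}[Main cusp estimate]\label{cuspprop}
The integral over the cusp of the number of generic non-special $T$ occurring at $g$ is $O(\cV Q^{-c})$ for some $c>0$.
\end{prop}

\begin{proof}
Where $\mu_1\ge1$, use \eqref{points} and Lemma \ref{shallow}. Now let $k\ge1$ be the number of $\mu_i$ less than $1$, and suppose that a generic non-special $T$ occurs. Let $Y_i$ be the span of $\alpha_1,\dots,\alpha_i$.

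If $\mu_i\mu_{n-i}<1$, then \eqref{small} makes both $Y_i$ and $TY_i$ orthogonal to $Y_{n-i}$. This forces $TY_i\subset Y_i$, which is impossible. Thus $\mu_i\mu_{n-i}\ge1$ for $0<i<n$, and in particular $k<n/2$. By \eqref{small}, $Y_k$ is isotropic.

Apply Lemma \ref{degree} to $Y_i$; by bilinearity we may take $\alpha,\beta$ among $\alpha_1,\dots,\alpha_i$. A non-zero element of $\OO$ has norm at least $1$. So \eqref{coeff}, together with the assumption that $T$ is not special, gives
\begin{equation}\label{lower}
\mu_i^{2d}Q_1\cdots Q_{n-2i}\ge1\quad(i\le k),\qquad\mu_1^{2d}Q_1\cdots Q_{n-2}\ge Q^\eta .
\end{equation}

Put $u_i=-\log\mu_i$. We bound $\sum_{i\le j}\max(0,u_i+u_j)$, to which only $i\le k$ contribute.
\begin{itemize}
\item The terms with $j\le k$ give $(k+1)\sum_{i\le k}u_i$.
\item The terms with $k<j<n-k$ give at most $(n-2k-1)\sum_{i\le k}u_i$.
\item For $j=n-l$ with $1\le l\le k$ we have $u_j\le-u_l$. These terms give at most $\sum_{i<l\le k}(u_i-u_l)=\sum_{i\le k}(k+1-2i)u_i$.
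\item The terms with $j=n$ vanish, since $u_n\le u_{n-1}\le-u_1$.
\end{itemize}
Hence \eqref{points} is $\ll\cV\prod_{i\le k}\mu_i^{-d(n+1-2i)}$. By Lemma \ref{frames} and \eqref{lower}, each dyadic range for $(\mu_1,\dots,\mu_k)$ contributes
\[
\ll\cV Q^\eps\prod_{i\le k}\big(\mu_i^{2d}Q_1\cdots Q_{n-2i}\big)^{-1/2}\ll\cV Q^{\eps-\eta/2}.
\]
By \eqref{lower} there are $O((\log Q)^k)$ such ranges.
\end{proof}

\section{Sieving to acceptable families}\label{sieve}

\subsection{Sieving in cubes}

For separable $f$, let $\omega(f)$ be the number of finite $v$ with $v(\Delta)\ge2$, and put $\omega(T)=\omega(\pi(T))$. For fixed $C$, we have $C^{\omega(f)}\ll_\eps Q^\eps$ on $U(\OO)\cap\cB(\rho)$.

Let $Z\subset V$ be the set of operators that are irregular or have at most $n-2$ distinct eigenvalues. Symmetric matrices of corank at least two have codimension $3$, so irregular operators have codimension at least $2$. At a regular $T$ the powers $1,\dots,T^{n-1}$ are independent, so $\pi$ is smooth there. Hence $Z$ has codimension at least $2$, and the hypersurface $\Delta=0$ is smooth outside $Z$. It follows that the condition $v(\Delta)\ge2$ has density $O(q_v^{-2})$ in $V(\OO_v)$, as it does in $U(\OO_v)$.

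A \emph{cube of side $Y$} in $\Lambda$ is a set $\{T_0+\sum m_ib_i:0\le m_i<Y\}$. Here $(b_i)$ is any $\Z$-basis of $\Lambda$, and $T_0\in\Lambda$ and the $b_i$ have size $Y^{O(1)}$. Cubes in $U(\OO)$ are defined likewise.

\begin{lem}\label{cubes}
As $Y\to\infty$, cubes equidistribute modulo every fixed integer. The following also hold, uniformly over cubes.
\begin{enumerate}
\item[(a)] For fixed $C$, the average of $C^\omega\mathbf 1_{\Delta\ne0}$ is $O(1)$, both in $\Lambda$ and in $U(\OO)$.
\item[(b)] The proportion of $T$ that reduce into $Z$ modulo some $v$ with $q_v>M$ is $O(1/M)+o(1)$.
\item[(c)] The non-generic $T\in\Lambda$, and the $f\in U(\OO)$ with Galois group other than $S_n$, lie in congruence sets of arbitrarily small density.
\item[(d)] For each $\eps>0$ there is $\kappa>0$ with the following property. If $E\subset U(\widehat\OO)$ is a fixed compact open set of measure less than $\kappa$, then the proportion of $T$ with $\pi(T)\in E$ is at most $\eps+o(1)$.
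\end{enumerate}
\end{lem}

\begin{proof}
Equidistribution is clear. In (a) and (b) we may ignore finitely many primes.

(a) We use the device of van der Corput and Landreau \cite{La}. Let $q$ be the product of the rational primes below the places counted by $\omega$, and suppose there are $t$ such primes. We have $q\le Y^{j/2}$ for a fixed integer $j$. The product of the smallest $\lfloor t/j\rfloor$ of these primes is at most $Y^{1/2}$. Hence $C^\omega\ll\sum_{e\mid q,\ e^2\le Y}\prod_{p\mid e}C_1$ for some constant $C_1$. The condition $e\mid q$ is periodic modulo $e^2$, so it holds on a proportion $\ll\prod_{p\mid e}O(p^{-2})$ of the cube. The sum over $e$ converges.

(b) Places above rational primes $p\le Y$ contribute $O(\sum_{q_v>M}q_v^{-2})$. For the others, choose two coprime polynomials on $V$ vanishing on $Z$. Their norms to $\Q$ are coprime, since distinct conjugates involve disjoint sets of variables. Scale these norms to be primitive integral polynomials on $\Lambda$. In the variables $m_i$ they remain primitive and coprime, and their coefficients have size $Y^{O(1)}$.

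We apply the uniform Ekedahl sieve of \cite[Lemma 2.1]{BHB}. It states that coprime integral polynomials of bounded degree and height at most $H$ have a common prime factor larger than $Y$ on a proportion $O(\log(YH)/Y)$ of a cube of side $Y$. Here this is $o(1)$.

(c) At all large $v$, each separable factorisation type has density bounded below in $U(\OO_v)$. The same holds in $V(\OO_v)$ by the last paragraph of Section \ref{param}. A subgroup of $S_n$ meeting every conjugacy class is $S_n$, which gives the claim on Galois groups. Over a totally split $f$, \eqref{measure} distributes $\delta$ equally among $2^{n-1}$ even classes, and at most two of them come from $F_v^\times$. So at each large $v$, a set of density bounded below forces $\delta\notin F^\times K^{\times2}$. Using many places proves (c).

(d) Outside a subset of $\widehat\Lambda$ of measure $O(1/M)$, we have $v(\Delta)\le1$ for all $q_v>M$. On the remaining set, the pushforward of Haar measure under $\pi$ is a product of two measures. The factor at the large places is at most $\prod c_v$ times Haar measure. The factor at the finitely many other places is absolutely continuous, because $\pi$ is a submersion almost everywhere. Thus the whole pushforward is absolutely continuous.
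\end{proof}

Suppose that a lattice has a basis of size $O(Q^{-2\eta})$ relative to the sides of a box, and that all the data have size $Q^{O(1)}$. Tile the lattice by cubes of side $\lfloor Q^\eta\rfloor$. The $t$-neighbourhood of the boundary of a semialgebraic subset of the unit box has volume $O(t)$. So the boundary of a semialgebraic subset of our box meets only a proportion $O(Q^{-\eta})$ of the tiles.

After scaling by units, this applies to $U(\OO)$ in the coefficient box of $\cB(\rho)$, whose sides are $\gg Q^{1/d}$. For semialgebraic $\Omega\subset\cB(\rho)$ and fixed compact open $E\subset U(\widehat\OO)$, we obtain
\begin{equation}\label{polys}
\#(U(\OO)\cap\Omega\cap E)=\Vol(\Omega)\Vol(E)+o(|\rho|),\qquad\sum_{f\in U(\OO)\cap\cB(\rho),\ \Delta\ne0}C^{\omega(f)}\ll|\rho|.
\end{equation}

\begin{prop}\label{count}
Fix $C\ge1$.
\begin{enumerate}
\item[(a)] Let $\phi$ be the restriction of $\phi_0$ to the operators that are regular modulo every $v\notin S$. If $I(\phi,T)\ll C^{\omega(T)}$, then
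\[
\sum\nolimits'I(\phi,T)=2\,m(\cT)\int\phi+o(|\rho|).
\]
\item[(b)] For each $\eps>0$ there are $M$ and $\kappa>0$ with the following property. Let $E\subset U(\widehat\OO)$ be a fixed compact open set of measure less than $\kappa$. Let $\phi$ be the restriction of $\phi_0$ to the operators that lie over $E$ or reduce into $Z$ at some $v$ with $q_v>M$. Then
\[
\sum\nolimits'C^{\omega(T)}\min(1,I(\phi,T))\le(\eps+o(1))|\rho|.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In both sums the weights are $O(Q^{\eps'})$ for every $\eps'>0$. So special pairs contribute $o(|\rho|)$ by Lemma \ref{special}. Apply \eqref{average}, inserting $C^\omega$ in case (b). By Proposition \ref{cuspprop} and \eqref{volG}, the non-special operators in the cusp also contribute $o(|\rho|)$.

For $g$ in the main body, all sides of $\mathcal P_g$ are at least $Q^{2\eta}$, and $\Lambda$ has a basis with bounded coordinates. The $\alpha_i$, and hence the points of $\mathcal P_g$, have size $Q^{O(1)}$. We may therefore tile by cubes.

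In case (a), $\phi$ differs from a locally constant function only on the set in Lemma \ref{cubes}(b). Let $M\to\infty$ and use Lemma \ref{cubes}(c). This shows that the inner sum in \eqref{average} is $\int\phi\int\phi_\infty+o(\cV)$. The main bodies have total volume $2-o(1)$. Now (a) follows from \eqref{volG} and \eqref{phiinf}.

In case (b), apply Cauchy--Schwarz in each cube, with parts (a), (b) and (d) of Lemma \ref{cubes}. The inner sum is then at most an arbitrarily small multiple of $\cV$, and \eqref{volG} finishes the proof.
\end{proof}

\subsection{The tail estimate}

The next theorem takes the place of the conjectural estimate in \cite{Si2}. Without the weights and for the homogeneous height, quantitative estimates of this kind were proved in \cite{BSW1} over $\Q$; see \cite{Ol} for number fields.

\begin{thm}\label{tail}
Given $C\ge1$ and $\eps>0$, there are $M$ and $\kappa>0$ such that, for each fixed compact open $E\subset U(\widehat\OO)$ of measure less than $\kappa$,
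\[
\sum_fC^{\omega(f)}|\Cl(K_f)[2]|\le(\eps+o(1))|\rho|.
\]
The sum is over the irreducible $f\in U(\OO)\cap\cB(\rho)$ that lie in $E$ or have $v(\Delta)\ge2$ for some $v$ with $q_v>M$.
\end{thm}

\begin{proof}
Call $f$ \emph{poor} if $\Sel_S(K)$ lies in the image of $F^\times$. Recall that at a place with $v(\Delta)\le1$, an element of $F^\times$ is even in $K_v$ only if it is even in $F_v$. For poor $f$ this gives
\[
|\Sel_S(K)|\le2^{|S|+\omega(f)}|\Cl(F)[2]|.
\]
The group of everywhere even classes surjects onto $\Cl(K)[2]$. The same reasoning therefore gives $|\Cl(K)[2]|\ll2^{\omega(f)}$, with a constant independent of $S$.

Suppose that $f$ splits into distinct linear factors modulo $t$ of the primes in $S$. The $S$-units show that $|\Sel_S(K)|\ge2^{|S|+t}$. So a poor $f$ has $t\le\omega(f)+O(1)$. By \eqref{polys}, the number of poor $f$ is at most an arbitrarily small multiple of $|\rho|$ once $S$ and then $Q$ are large. By Cauchy--Schwarz and \eqref{polys}, we can fix $S$ so that they contribute at most $(\eps/2+o(1))|\rho|$.

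If $f$ is not poor, at least half of the coset in Lemma \ref{hecke} is generic. This gives at least $\frac12|\Cl(K)[2]|$ generic pairs. Let $v\notin S$ have $v(\Delta)\ge2$. If $R_v$ were maximal and $f$ had at least $n-1$ distinct roots modulo $v$, then the ramification would be tame and we would have $v(\Delta)\le1$. So the lift in Lemma \ref{hecke} reduces into $Z$ at $v$.

For each $A\in\mathcal A_S$, let $\phi_0$ be the indicator function of $\mathcal C_A\cap\pi^{-1}(U(\widehat\OO))$, and take $\cT=\pi^{-1}(\cB(\rho)\setminus\{\Delta=0\})$. Take $M$ larger than the norms of the primes in $S$. With $\phi$ as in Proposition \ref{count}(b), all the orbits just constructed for the $f$ in our sum have $I(\phi,T)\ge\Vol(\cK)$. That proposition now bounds the rest of the sum.
\end{proof}

\section{The product of local volumes and the local mass}\label{mass}

Let $\mathfrak M$ be the right side of \eqref{master}, and put $\sigma=\prod_{v\nmid\infty}\Vol(\Sigma_v)>0$.

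\begin{prop}\label{oneshape}
For semialgebraic $\Omega\subset\cB(\rho)\cap\prod_{v\mid\infty}\Sigma_v$,
\[
\#(\fR\cap\Omega)=\sigma\Vol(\Omega)+o(|\rho|),\qquad\sum_{f\in\fR\cap\Omega}|\Sel(f)|=\mathfrak M\,\sigma\Vol(\Omega)+o(|\rho|).
\]
\end{prop}

\begin{proof}
\emph{Step 1: truncation.} Fix $\eps>0$. Let $S$ be large, containing the exceptional places of $\Sigma$, $\cL$ and $\psi$. For finite $v\in S$, choose a compact open $\Sigma_v'\subset\Sigma_v$ of nearly full measure. Put $\Sigma_v'=\Sigma_v$ at infinity. Define
\[
w_v(f,\delta)=\mathbf 1[f\in\Sigma_v',\ \delta\in\cL_v(f)]\quad(v\in S),\qquad w_v=w_v^0\quad(v\notin S),\qquad w=\prod_vw_v .
\]
Allowing odd valuations above one more place of $F$ enlarges a Selmer group by a factor of at most $2^n$. So both $|\Sel(f)|$ and $\sum_\delta w(f,\delta)$ are $O(4^{n\omega(f)}|\Cl(K)[2]|)$, uniformly in $S$.

By Lemma \ref{cubes}(c), there is a compact open set $E$ of small measure containing every $f$ whose Galois group is not $S_n$ or which lies in some $\Sigma_v\setminus\Sigma_v'$. Call an irreducible $f$ \emph{ordinary} if $f\notin E$ and $v(\Delta)\le1$ outside $S$. By Theorem \ref{tail}, we can choose $S$, the $\Sigma_v'$ and $E$ so that the other irreducible $f$ contribute $O(\eps|\rho|)$ to every sum below. For ordinary $f$, the weight $w(f,\delta)$ is the indicator of the condition that $f\in\fR$ and $\delta\in\Sel(f)$. The first assertion already follows from \eqref{polys}.

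\emph{Step 2: the non-generic classes.} For ordinary $f$, the map $F^\times/2\to K^\times/2$ is injective, because $K/F$ has no quadratic subextension. The non-generic Selmer classes are thus the $a\in\Sel_S(F)$ that lie in $\cL_v$ for all $v\in S$. For any $f$ there are $O(2^{\omega(f)})$ such $a$, uniformly in $S$. By \eqref{polys}, they contribute
\[
\Vol(\Omega)\sum_{a\in\Sel_S(F)}\prod_{v\in S}\int w_v(f,a)\,df+O(\eps|\rho|).
\]
Here and below, the integral at an infinite place means the constant value of the integrand on $\Sigma_v$.

\emph{Step 3: the generic classes.} If $w(f,\delta)\ne0$, then $A_\delta\in\mathcal A_S$. Fix $A\in\mathcal A_S$. For finite $v\in S$, the proof of Lemma \ref{hecke} gives a compact open set meeting every orbit over $\Sigma_v'$. Let $\chi_v$ be its indicator function. The action is proper where $\Delta\ne0$, so $I_v(\chi_v,\cdot)$ is finite, positive and locally constant over $\Sigma'_v$. The function $\phi_v=\chi_vw_v/I_v(\chi_v,\cdot)$ is then locally constant, has compact support, and has orbital integral $w_v$.

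Apply Proposition \ref{count}(a) with these functions, letting $\cT$ be the set of $T$ over $\Omega$ that satisfy the conditions $\cL_v$ at infinity. On $\cT$ we have $I(\phi,T)=w(f,\delta)\prod_{v\notin S}c_v$. The same product of the $c_v$ appears in $\int\phi$ and cancels. By \eqref{groupoid} and \eqref{measure},
\[
\sum_{\substack{(f,\delta)\text{ generic}\\ f\in\Omega,\ A_\delta\cong A}}w(f,\delta)=2\Vol(\Omega)\prod_v\int2^{1-\nu_v}\sum_{\delta:\,A_\delta\cong A\otimes F_v}w_v(f,\delta)\,df+o(|\rho|).
\]

\emph{Step 4: the sum over quadratic spaces.} Fix $b\in F^\times/2$. Consider local spaces $A_v$ of dimension $n$ and determinant $(-1)^{n/2}b$, almost all unimodular. For fixed dimension and determinant, the Weil index is a constant times the Hasse invariant, and it satisfies the product formula \cite{We}. By Hasse--Minkowski and \cite[72:1]{OM}, the product $\prod_v\gamma_v(A_v)$ is $1$ if the collection comes from a global space, which is then unique, and $-1$ otherwise.

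So we may replace the factor $2$ by $1+\prod_v\gamma_v(A_v)$ and sum over all collections. The generic classes contribute
\begin{equation}\label{bsum}
\Vol(\Omega)\sum_{j=0}^1\sum_{b\in F^\times/2}\prod_v\Phi_v^j(b)+o(|\rho|),\qquad\Phi_v^j(b)=\int2^{1-\nu_v}\sum_{N\delta=b}w_v(f,\delta)\gamma_v(A_\delta)^j\,df .
\end{equation}

\emph{Step 5: passage to the limit.} Let $\Sigma_v'$ exhaust $\Sigma_v$, and then let $S$ exhaust the places. For large $v$, \eqref{good} gives
\[
\Phi_v^j(b)=\mathbf 1[v(b)\text{ is even}]+O(q_v^{-2}).
\]
This holds both for $w_v^0$ and for the weight $\mathbf 1[f\in\Sigma_v,\ \delta\in\cL_v]$. The integrals in Step 2 satisfy the same estimate. Hence the term indexed by $b$, or by $a$, is $\ll\prod O(q_v^{-2})$, the product being over the large places where its valuation is odd. This bound is summable, so dominated convergence applies. Step 2 yields the first term of \eqref{master}.

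Finally, by class field theory, $F^\times/2$ is discrete in the restricted product of the groups $F_v^\times/2$, and is its own annihilator under the Hilbert symbol. Give each point of $F_v^\times/2$ mass $\frac12$. The resulting product measure is self-dual, by the product formula for $2$. Poisson summation gives
\[
\sum_b\prod_v\Phi_v^j(b)=\sum_a\prod_v\frac12\sum_{b\in F_v^\times/2}\Phi_v^j(b)\,(a,b)_v .
\]
To justify it, expand the product in the terms $O(q_v^{-2})$. This writes it as a series of locally constant functions of compact support, with absolute convergence on both sides. Substituting in \eqref{bsum} gives the other two terms of \eqref{master}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selmer}]
Sum Proposition \ref{oneshape} over the sets $\Omega_{X,\rho}$. Only finitely many dyadic shapes have $Q$ below a given bound, while $\Vol(\Omega_X)\to\infty$. By Lemma \ref{dyadic}, the total error is $o(\Vol(\Omega_X))$.
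\end{proof}

\section{Statistical consequences}\label{consequences}

\subsection{The finite masses}

By Hecke's theorem for $F$, we may choose $\psi$ so that the conductor of every $\psi_v$ has even exponent. Write $\langle\ ,\ \rangle$ for the product of the Hilbert symbols of the factors of $K_v$. Then $\langle a,\delta\rangle=(a,N\delta)_v$ for $a\in F_v^\times$.

The index $\gamma_v(A_\delta)$ is the product, over the factors of $K_v$, of the indices of $\delta x^2$ for the character $\psi'=\psi_v(\Tr(\,\cdot\,/f'(\theta)))$. Weil's relation between indices and Hilbert symbols \cite{We} therefore gives
\begin{equation}\label{quadratic}
\gamma_v(A_{\delta\delta'})=\gamma_v(A_\delta)\gamma_v(A_{\delta'})\langle\delta,\delta'\rangle .
\end{equation}
For $a\in F_v^\times$ the space $A_a$ is hyperbolic, so $\gamma_v(A_a)=1$.

\begin{lem}\label{unram}
Let $v$ be finite, possibly dyadic, and let $\xi$ generate $\ff_v$. If $K_v(\sqrt\delta)/K_v$ is unramified, then $\gamma_v(A_\delta)=\langle\xi,\delta\rangle$.
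\end{lem}

\begin{proof}
Work in one factor of $K_v$, with ring of integers $\mathfrak o$. We may take $\delta$ to be a unit in $1+4\mathfrak o$. For a character $\psi_0$ of conductor $\mathfrak o$, the index of $\delta x^2$ is the phase of $\sum_{x\in\frac12\mathfrak o/\mathfrak o}\psi_0(\delta x^2)$. This sum is the same for $\delta$ as for $1$. By Weil's relation, for the character $\psi_0(t\,\cdot)$ the ratio of the two indices is the Hilbert symbol of $t$ and $\delta$. The conductor of $\psi'$ is $\ff_v$ times a square, and $\gamma_v(A_1)=1$. The lemma follows.
\end{proof}

\subsection{Averages for the class group and narrow class group}

\begin{proof}[Proof of Theorem \ref{main}]
We count quadratic characters of each class group. At finite $v$, take $\cL_v$ to be the group of unramified classes. It has order $2^{\nu_v}$, and its annihilator is the group of even classes. So the factor in \eqref{master} with $j=0$ is $\PP_v(a\text{ is even in }K_v)$. By Lemma \ref{unram}, the factor with $j=1$ is $\PP_v(a\ff_v\text{ is a square})$. It remains to compute the infinite factors.

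For $\Cl$, take $\cL_v$ trivial at infinity. The first term is $\cG$, and for both values of $j$ the infinite factors multiply to $2^{-r_1-r_2}$.

For $\Cl^+$, take $\cL_v=K_v^\times/2$ at infinity. The first term is $\cG^+$. For $j=0$, the infinite factors multiply to $2^{-r_2}$ if $a$ is totally positive in $K$, and to $0$ otherwise. For $j=1$, let $v$ be real and let $f$ have $r$ real roots at $v$. Changing the sign of $\delta$ at one root multiplies $\gamma_v(A_\delta)$ by $\pm i$, according to the sign of $f'$ there. These signs alternate and $r$ is even. So for either sign of $a$,
\[
2^{-\nu_v}\sum_\delta(a,N\delta)_v\gamma_v(A_\delta)=2^{-\nu_v}\big((1+i)(1-i)\big)^{r/2}=2^{-n/2}.
\]
A complex place gives $2^{-n}$. The product is $2^{-nd/2}$.

For $\Cl^*$ with $F=\Q$ and $r_1>0$, the characters correspond to $\cL_\infty=\{\pm1\}$. The first term is $\cG^+$. Since $N(-1)=1$ and $\gamma_\infty(A_{-1})=1$, the infinite factor is $2^{1-r_1-r_2}$ for both values of $j$.
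\end{proof}

\begin{proof}[Proof of Theorem \ref{sample} and Corollary \ref{odd}]
In this family $\ff$ is trivial, and every place of $F$ has an unramified place of $K$ above it. Hence $\cG=|\Cl(F)[2]|$ and $\cS=\cS^\ff=2^{t}|\Cl(F)[2]|$, where $t$ is the number of infinite places of $F$. As $u=r_1+r_2-t$, the theorem follows.

The extension $K/F$ has no non-trivial abelian subextension, so $\Cl(K)$ surjects onto $\Cl(F)$. The ratio $|\Cl(K)[2]|/|\Cl(F)[2]|$ is thus a positive integer. Its average is $1+2^{1-u}\le\frac32$, because $u\ge2$. So it equals $1$ on a set of lower density at least $\frac12$. Any finite list of fields can be excluded by further splitting conditions, which do not change the average. Hence infinitely many fields occur.
\end{proof}

\subsection{Explicit constants over $\Q$}

\begin{proof}[Proof of Corollary \ref{overQ}]
For maximal $R_p$, the ideal $(p)$ is a square exactly when $f$ is a square modulo $p$. To evaluate $\cS$ and $\cS^+$, let $a$ run over the squarefree integers. To evaluate $\cG$ and $\cG^+$, write $a$ as an element of $\{1,-4,8,-8\}$ times a product of distinct factors $(-1)^{(p-1)/2}p$ with $p$ odd. This gives the stated formulas.

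Now take the full family, and put $m=n/2$. Write $f=h^2+pk$, where $h$ is a fixed monic lift of a polynomial of degree $m$ over $\mathbb F_p$. By Dedekind's criterion, $R_p$ is maximal exactly when $k$ is coprime to $h$ modulo $p$. There are $p^m$ choices of $h$, and averaged over them coprimality has probability $1-1/p$. Maximal orders have density $1-p^{-2}$, by a theorem of Lenstra (see \cite{BSW1}). So $e_p=p^{-m}(1-1/p)/(1-p^{-2})$, as claimed.

Let $p=2$. Adjoining $\sqrt D$ can be unramified only if all ramification indices of $K_2$ are even. So assume $f=h^2+2k$, and put $B=R_2/2=\mathbb F_2[x]/(h^2)$. Then $k$ is uniformly distributed in $B^\times$. Recall that a unit defines an unramified extension exactly when it is a square modulo $4$.

A square root of $-1$ modulo $4$ must have the form $1+hy$. Since $(1+hy)^2+1=2(1+hy-ky^2)$, one exists exactly when $k=z^2+hz$ for some $z\in B^\times$. The additive map $z\mapsto z^2+hz$ has kernel $hB$, of order $2^m$, and $z$ is a unit exactly when its image is. Thus $t_{-4}=2^{-m}e_2$.

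Modulo squares, $\pm2=\mp k$. The probability that $k$ is a square in $B^\times$ is $2^{-m}$. Its class in $B$ determines the ring $R_2/4$, and $\mp k$ is uniformly distributed among the $2^n$ lifts of this class. The $2^m$ square roots of $k$ in $B$ have distinct squares modulo $4$, because $R_2$ is maximal. Thus $t_{\pm8}=2^{-m}\cdot2^{m-n}e_2=2^{-n}e_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orders}]
Let $M$ be the image of $R_p^\times$ in $K_p^\times/2$. The quadratic characters of $\Pic(R)$ form the Selmer group with $\cL_p=M^\perp$ and $\cL_\infty$ trivial. For odd $p$, an $a\in\Q_p^\times$ lies in $\cL_p$ exactly when its valuation is even or $f$ is a square modulo $p$. So the first term of \eqref{master} is $\cG_0$.

The group $K_p^\times/R_p^\times$ has rank $\nu_p$, so $2^{-\nu_p}|\cL_p|=|(K_p^\times/R_p^\times)[2]|$. The factor with $j=0$ is therefore the expected number of invertible ideals with square $aR_p$. Summing over $a$ gives $2^{1-r_1-r_2}\prod i_p$.

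For $j=1$ and odd $p$, \eqref{quadratic} turns the inner sum into $\sum_{\delta\in a\cL_p}\gamma_p(A_\delta)$. For $\delta\in R_p^\times$ the lattice $R_p$ is self-dual, so $\gamma_p(A_\delta)=1$ on $M$. By \eqref{quadratic}, the sum over a coset of $M$ outside $\cL_p$ vanishes. So the inner sum is $0$ if $a\notin\cL_p$, and otherwise it equals the sum over all of $K_p^\times/2$.

Split this last sum into cosets of the unit classes. By Lemma \ref{unram} and \eqref{quadratic}, only the coset of $\xi$ contributes. It gives $2^{\nu_p}$, since $\OO_{K_p}$ is self-dual for $A_\xi$. Thus the factor at $p$ is $\PP_p(a\in\cL_p)$. At $2$ the factor is the same as in Theorem \ref{main}. Summing over $a$ gives $2^{1-r_1-r_2}\prod(1+e_p)$.
\end{proof}

\end{document}
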